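\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,stmaryrd,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\GL}{\mathrm{GL}}
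\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\KS}{\mathrm{KS}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}

\title[Local-global compatibility for Hilbert modular varieties]{$p$-adic Local-Global Compatibility for Hilbert Modular Varieties at Arbitrarily Ramified Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a totally real field and $p$ any odd prime. We consider the completed homology of Hilbert modular varieties, localized at a modular Galois representation with large image. We prove that it is the base change to the global deformation ring of a tensor product of modules which depend only on the local Galois representations. The isomorphism is integral and needs no hypothesis at the places above $p$. It follows that the representations of $\GL_2(F\otimes\bQ_p)$ on the mod $p$ and $p$-adic Hecke eigenspaces are purely local, and that the patched module descends to the local deformation ring. The factor at $p$ is characterized by an explicit formula, as a completed quotient of the Gelfand-Graev representation. The proof rests on a $q$-expansion principle for completed cohomology, which we establish using Pappas-Rapoport models.
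\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Modular curves}
Emerton showed in \cite{Em} that, under mild hypotheses, the localized completed cohomology of modular curves is a tensor product of local factors over the Hecke algebra. The factor at $\ell\neq p$ is given by the local Langlands correspondence in families of Emerton and Helm \cite{EH}. The factor at $p$ is given by the $p$-adic local Langlands correspondence for $\GL_2(\bQ_p)$. In particular, the action of $\GL_2(\bQ_p)$ on the eigenspace of a Galois representation $r$ depends, up to multiplicity, only on $r|_{G_{\bQ_p}}$. The proof uses the representation theory of $\GL_2(\bQ_p)$ in an essential way, as does the later approach of \cite{CEG2}.

\subsection{Totally real fields at unramified primes}
Let $F$ be totally real of degree $d$. Building on the geometric Jacquet-Langlands relation of Tian and Xiao \cite{TX}, Caraiani and Tamiozzo proved in \cite{CT} that the cohomology of Hilbert modular varieties, localized at a representation with non-solvable image, lies in degree $d$. They deduced a version of Emerton's theorem when $p$ splits completely in $F$ and the residual representation is irreducible above $p$.

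For $F_v\neq\bQ_p$ there are far more mod $p$ representations of $\GL_2(F_v)$ than Galois representations \cite{BP}, and no local correspondence is available with which to compare cohomology. One therefore tries to define the correspondence by cohomology. This requires the resulting representation to be independent of the global situation, which is known as the \emph{locality problem}. Its version in families, raised in \cite{CEG1}, asks whether the patched module $M_\infty$ descends to the local deformation ring.

For $p$ unramified and generic local representations, Dotto and Le \cite{DL} proved the locality of a finite-dimensional piece of the eigenspace, its diagram. The recent paper \cite{BHH} explores strategies for the whole representation and leaves the problem open, even for $[F_v:\bQ_p]=2$.

\subsection{Pappas-Rapoport models}
When $p$ ramifies, Hilbert modular varieties still have smooth integral models, introduced by Pappas and Rapoport \cite{PR}. Reduzzi and Xiao \cite{RX} stratified their special fibers, and Micolet \cite{Mic} described the strata in terms of quaternionic Shimura varieties. We use these models to show that, at infinite level at $p$, the ordinary stratum already determines the cohomology in degree $d$. That stratum is governed by $q$-expansions, and $q$-expansions are products of local Whittaker functions. This leads to a solution of the locality problem for Hilbert modular varieties.

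\subsection{Overview of the paper}

\subsubsection{Local-global compatibility}
Let $p>2$, and let $E/\bQ_p$ be a finite extension with ring of integers $\cO$ and residue field $\bF$. We allow finite extensions of $E$ throughout. A \emph{global datum} $(F,\bar r,S)$ consists of:
\begin{itemize}
\item a totally real field $F$, whose degree we denote by $d$;
\item a modular representation $\bar r:G_F\to\GL_2(\bF)$ with non-solvable image, whose projective image is neither $\mathrm{PSL}_2(\bF_5)$ nor $\mathrm{PGL}_2(\bF_5)$ if $p=5$;
\item a non-empty finite set $S$ of finite places prime to $p$, such that $\bar r$ is unramified away from $S$ and $p$.
\end{itemize}
Its \emph{local datum} is the collection $\cD=(F_v,\bar r|_{G_{F_v}})_{v|p}$, taken up to isomorphism.

Let $\zeta$ be the Teichm\"uller lift of $\bar\chi_{\rm cyc}\det\bar r$. All deformations will have determinant $\zeta\chi_{\rm cyc}^{-1}$. Write $R_{F,S}$ for the global deformation ring, and $R_p$, $R_S$ for the completed tensor products of the framed local deformation rings above $p$ and in $S$. A choice of frames makes $R_{F,S}$ an algebra over $R_p\hot R_S$.

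Put $G=\GL_2(F\otimes\bQ_p)$. Let $K^p$ be the tame level which is maximal outside $S$ and is a sufficiently deep principal congruence subgroup $K_S$ at $S$. Write $\widetilde H_d(K^p)_\fm$ for the completed homology with coefficients in $\cO$ and central character $\zeta$, localized at $\bar r$ (see section \ref{patching}). Finally, let $\Lambda_S$ be the $R_S$-module of $K_S$-invariants in the Emerton-Helm family.

\begin{thm}\label{main}
Let $\cD$ be the local datum of a global datum. There is an $R_p[G]$-module $L_\cD$, depending only on $\cD$, such that for every global datum with local datum $\cD$ there is an isomorphism
\[
\widetilde H_d(K^p)_\fm\;\simeq\;(L_\cD\hot_\cO\Lambda_S)\hot_{R_p\hot R_S}R_{F,S}.
\]
It respects the actions of $R_{F,S}$, of $G$, and of the Hecke algebra of $K_S$. Furthermore, the patched module satisfies $M_\infty\simeq L_\cD\hot_\cO\Lambda_S\llbracket x_1,\dots,x_g\rrbracket$.
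\end{thm}

The fields $F_v$ may be wildly ramified, and $\bar r|_{G_{F_v}}$ may be reducible or even scalar. By the argument of \cite[Appendix A]{GK}, every two-dimensional mod $p$ representation of the Galois group of a $p$-adic field occurs, up to twist, in some global datum. Taking fibers and dualizing gives the following.

\begin{cor}\label{locality}
The eigenspace of $\bar r$ in the mod $p$ completed cohomology is isomorphic to $\pi_\cD^{\oplus m}$, where
\[
\pi_\cD=\Hom_{\rm cts}(L_\cD\otimes_{R_p}\bF,\bF),\qquad m=\dim\Lambda_S\otimes_{R_S}\bF.
\]
For a deformation $r:G_{F,S}\to\GL_2(\cO)$, the eigenspace of $r$ in the $p$-adic completed cohomology is a finite sum of copies of the Banach representation $\Hom_{\rm cts}(L_\cD\otimes_{R_p,r}\cO,E)$, which depends only on $(r|_{G_{F_v}})_{v|p}$.
\end{cor}

In corollary \ref{oneplace} we show that the places above $p$ can also be separated.

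\subsubsection{The local module}
Let $\cW$ be the Gelfand-Graev representation of $G$, with its obvious integral structure, and let $K_n$ be the principal congruence subgroup of level $p^n$. Each potentially semistable point $x$ of $R_p$ of weight two gives a smooth representation $\pi(x)$ of $G$. When $\pi(x)$ is generic, it receives a map from $\cW$ which is unique up to scalar. Let $\Lambda_n$ be the image of
\[
R_p\otimes\cW^{K_n}\longrightarrow\prod_x\pi(x)^{K_n}.
\]
This is the recipe that produces the Emerton-Helm family when $\ell\neq p$ \cite{Hel,HM}. We show that it also works for $\ell=p$: modulo any power of $p$, and after a large extension of scalars, the direct systems $(\Lambda_n)$ and $((L_\cD)_{K_n})$ are almost isomorphic. This property characterizes $L_\cD$ (definition \ref{whittaker} and proposition \ref{rigid}).

\subsubsection{A $q$-expansion principle}
Let $X_n$ be the Hilbert modular variety of level $K^pK_n$ over $C=\bC_p$. The group $H^d(X_n^{\tor},\cO_X)$ is dual to the cusp forms of parallel weight two. Let $\cP_n$ be the lattice dual to the forms $\eta$ such that $p^{nd}\eta$ has integral $q$-expansion at every cusp.

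\begin{thm}\label{qintro}
For every $r\geq1$, the Hodge-Tate map induces an almost isomorphism
\[
\varinjlim_n\,(\cP_n)_\fm/p^r\longrightarrow\varinjlim_n\,H^d(X_n,\cO)_\fm\otimes_\cO\cO_C/p^r.
\]
The rate at which its kernel and cokernel die in the tower is independent of the tame level.
\end{thm}

At each finite level the map misses most of the cohomology, since holomorphic forms account for only one Hodge type out of $2^d$. Scholze's results \cite{Sch2} show that the other types are absorbed in the limit, provided that integrality is measured on a blow-up of the usual model. The difficulty is that most components of this blow-up contain no cusp. We use the action of $G$ to move each component close to the ordinary locus, and then bound the discrepancy by means of the Kodaira-Spencer map. The uniformity in the tame level is what allows us to patch.

The blow-up comes from Pilloni and Stroh \cite{PS}. The link between the Kodaira-Spencer and Hodge-Tate maps goes back to Faltings, and is central to the work of Pan \cite{Pan} and He \cite{He}. Kirillov models have been used to study completed cohomology and Igusa varieties by Colmez and Wang \cite{CW} and by Howe \cite{How}. Coherent cohomology of modular curves is patched in \cite{Bao}.

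\subsubsection{Scope and advice for the reader}
We do not treat Shimura curves or definite groups, and we do not describe the Galois action on cohomology. Complex conjugations split $L_\cD$ into $2^d$ summands. We expect these to be isomorphic, but do not prove it.

Section \ref{local} is purely local. Sections \ref{models} and \ref{qexp} prove Theorem \ref{qintro} and use no deformation theory. Section \ref{global} proves Theorem \ref{main}. On a first reading of sections \ref{models} and \ref{qexp}, it may help to take $F=\bQ$.

\section{Local Whittaker Lattices}\label{local}
In this section we define the lattices $\Lambda_n$, and show that they determine at most one module over $R_p$.

\subsection{Notation}
Let $C\supset E$ be the completion of $\overline{\bQ}_p$. Fix an isomorphism $\bC\simeq C$ and compatible elements $p^\epsilon\in C$ for $\epsilon\in\bQ_{>0}$. We write $U$ and $Z$ for the upper unipotent subgroup and the center of $\GL_2$, and $t(y)=\mathrm{diag}(y,1)$. Let $\fd$ be the different of $F$. Let $\psi=\prod\psi_v$ be the character of $U(\bA_{F,f})=\bA_{F,f}$ with $\psi(u)=e^{-2\pi i\Tr u}$ for $u\in F$. Each $\psi_v$ depends only on $F_v$.

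A direct system $(A_n)$ of $\cO_C$-modules is \emph{null} if, for all $n$ and $\epsilon$, there is an $n'$ such that $p^\epsilon$ kills the map $A_n\to A_{n'}$. A map of systems is an \emph{equivalence} if its kernel and cokernel are null. For a family of systems, we add the word \emph{uniform} if $n'$ can be chosen independently of the member. Uniformly null families are closed under subquotients and extensions.

\begin{lem}\label{inverse}
A map $f:(A_n)\to(A'_n)$ is an equivalence if and only if, for all $n$ and $\epsilon$, there are $n'$ and $\Psi:A'_n\to A_{n'}$ such that $\Psi f$ and $f\Psi$ are $p^\epsilon$ times the transition maps. One can take $\Psi$ to be linear over any ring over which $f$ is linear, and $n'$ to be uniform if $f$ is.
\end{lem}
\begin{proof}
The condition is clearly sufficient. Conversely, for $a'\in A'_n$, write $p^{\epsilon/2}a'=f(a)$ at a suitable higher level. At a still higher level, $\Psi(a')=p^{\epsilon/2}a$ is independent of the choice of $a$.
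\end{proof}

\subsection{The lattices}
Let $F_v/\bQ_\ell$ be a finite extension, where $\ell=p$ is allowed, with uniformizer $\varpi_v$. Fix $\bar\rho:G_{F_v}\to\GL_2(\bF)$, and define $\zeta$ and the framed deformation ring $R_v$ as in the introduction. Put $G_v=\GL_2(F_v)$ and $K_{v,n}=1+\ell^nM_2(\cO_v)$. We only consider $n\geq1$ such that $\zeta$ is trivial on $1+\ell^n\cO_v$.

By a \emph{point} we mean a homomorphism $x:R_v\to\overline E$. If $\ell=p$, we require it to be potentially semistable with Hodge-Tate weights $\{0,1\}$ at every embedding. Let $\pi(x)$ be the irreducible representation over $C$ attached to $\mathrm{WD}(x)$ by the Tate-normalized local Langlands correspondence. We call $x$ \emph{generic} if $\pi(x)$ is not a character.

The condition $\pi(x)^{K_{v,n}}\neq0$ singles out finitely many inertial types. Let $R_{v,n}$ be the corresponding reduced and flat quotient of $R_v$ \cite{Ki1}. The generic points are smooth points of $R_{v,n}[1/p]$ and form a dense open subset \cite{BG}. On this subset the inertial type and the rank of the monodromy are locally constant, and hence so is $\dim\pi(x)^{K_{v,n}}$.

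Let $\cW_v$ be the module of smooth functions $\varphi:G_v\to\cO_C$, compactly supported modulo $ZU$, such that $\varphi(zug)=\zeta(z)\psi_v(u)^{-1}\varphi(g)$. For generic $x$, uniqueness of Whittaker models gives a non-zero map $\cW_v\to\pi(x)$, unique up to scalar. Set
\[
\Lambda^C_{v,n}=\mathrm{Im}\Big(R_v\otimes_\cO\cW_v^{K_{v,n}}\longrightarrow\prod_{x\text{ generic}}\pi(x)^{K_{v,n}}\Big).
\]
As a quotient of the source, it does not depend on the scalars. The direct limit over $n$ is a smooth representation of $G_v$. Let $\cO_n$ be the ring of integers of $E_n=E(\mu_{\ell^n})$.

\begin{prop}\label{lattice}
We have $\Lambda^C_{v,n}=\Lambda_{v,n}\otimes_{\cO_n}\cO_C$ for a finitely generated module $\Lambda_{v,n}$ over $R_{v,n}\otimes\cO_n$, stable under the Hecke algebra of $K_{v,n}$. Its fiber over $C$ at a generic point $x$ is $\pi(x)^{K_{v,n}}$, and it embeds in a finite free $R_{v,n}\otimes\cO_n$-module.
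\end{prop}
\begin{proof}
Write $K=K_{v,n}$. Let $\varphi_g$ be the function supported on $ZUgK$ with value $1$ at $g$. It exists for $g=t(y)k$ with $k\in\GL_2(\cO_v)$ and $0\neq y\in\ell^{-n}\fd_v^{-1}$, and these functions span $\cW_v^K$.

\emph{Descent.} Let $\sigma\in\mathrm{Aut}(C/E_n)$ act on $\mu_{\ell^\infty}$ by $b\in1+\ell^n\bZ_\ell$. The semilinear operator $(\sigma\varphi)(g)=\sigma(\varphi(t(b^{-1})g))$ on $\cW_v[1/p]$ commutes with $G_v$ and fixes each of the above $\varphi_g$. Since $\pi(x)^\sigma\simeq\pi(\sigma x)$, it preserves the kernel defining $\Lambda^C_{v,n}[1/p]$. That kernel is therefore defined over $E_n$. We let $\Lambda_{v,n}$ be the $R_v\otimes\cO_n$-span of the $\varphi_g$.

\emph{Finiteness.} The Hecke operator $V=[Kt(\varpi_v^{-1})K]$ sends $\varphi_{t(y)}$ to $\varphi_{t(\varpi_vy)}$. So it suffices to show that $V$ is integral over $R_{v,n}$. Let $w$ be an element of the Weil group which lifts $\varpi_v$. The non-zero eigenvalues of $\zeta(\varpi_v)V$ on $\pi(x)^K$ come from the Jacquet module, and are eigenvalues of $w$ on $\mathrm{WD}(x)$. The latter are integral, by weak admissibility if $\ell=p$. The characteristic polynomial of $w$ has coefficients in $R_{v,n}[1/p]$ (see \cite{Ki1} if $\ell=p$). These are integral at every point, hence integral over $R_{v,n}$ by \cite[7.3.6]{dJ}. As $\dim\pi(x)^K$ is bounded, the claim follows.

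\emph{Fibers.} The fiber at $x$ surjects onto $\pi(x)^K$. On each block the Bernstein center is generated by traces of Weil elements, so it acts on $\Lambda^C_{v,n}[1/p]$ through $R_{v,n}\otimes C$, as in \cite[\S4]{CEG1}. The fiber is thus a quotient of $I^K$, where $I$ is the largest quotient of $\cW_v[1/p]$ on which the center acts as it does on $\pi(x)$. By \cite{BH,Hel}, $I$ has finite length and contains $\pi(x)$ exactly once.

Any other constituent of $I$ is a character. It occurs only if $\pi(x)$ is a twist of the Steinberg representation. In that case choose $f\in R_{v,n}$ which vanishes on the locus of zero monodromy, but not at $x$. Then $f$ kills the $\SL_2(\cO_v)$-invariants of $\Lambda_{v,n}[1/p]$, so no character contributes to the fiber.

\emph{Embedding.} It follows that $\Lambda_{v,n}[1/p]$ is a vector bundle on the generic locus. By construction $\Lambda_{v,n}$ injects into its sections there. It is therefore a finitely generated torsion-free module over a reduced ring, and so embeds in a free module.
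\end{proof}

Suppose now that $\ell\neq p$. Then $R_{v,n}=R_v$ for $n$ large \cite{Sho}, and we enlarge $E$ so that $\cO_n=\cO$. Choose a generator $y_v$ of $\varpi_v^{-1}\fd_v^{-1}$. Let $e_v$ be the idempotent attached to the character
\[
\begin{pmatrix}a&b\\0&1\end{pmatrix}\longmapsto\psi_v(y_vb)^{-1},\qquad a\in1+\varpi_v\cO_v,\quad b\in\cO_v,
\]
of a pro-$\ell$ group. On a smooth representation, its image is isomorphic to the top Bernstein-Zelevinsky derivative.

On each block, the top derivative of the Gelfand-Graev representation is free of rank one over the integral Bernstein center \cite[\S5]{Hel}. By \cite{HM}, this center acts on the $\pi(x)$ through a homomorphism to $R_v$, after extension of the residue field. Hence $\varinjlim\Lambda_{v,n}$ is the Emerton-Helm family, and
\begin{equation}\label{derivative}
e_v\Lambda_{v,n}\simeq R_v\qquad\text{for }n\text{ large}.
\end{equation}

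\subsection{Whittaker structures}
Let $\cD=(F_v,\bar\rho_v)$ be any finite collection of $p$-adic fields and residual representations. Write $G$ and $K_n$ for the products of the $G_v$ and the $K_{v,n}$. Write $R_p$, $R_{p,n}$ and $\Lambda_n$ for the completed tensor products of the $R_v$, $R_{v,n}$ and $\Lambda_{v,n}$, the last one taken over $\cO_n$. As $p$ is odd, $K_n$ is the product of its scalar and determinant one subgroups. The scalars will always act trivially, so we identify $K_n$ with its determinant one subgroup when convenient.

Let $B_0$ be a complete noetherian local $\cO$-algebra with residue field $\bF$, and put $B=R_p\hot B_0$. Let $\cH$ be an $\cO$-algebra of auxiliary operators. An \emph{admissible module} is a finitely generated $B\llbracket K_1\rrbracket$-module $M$ which is projective as a compact $\cO\llbracket K_1\rrbracket$-module, together with a compatible action of $G$ with central character $\zeta$ and a commuting action of $\cH$.

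Write $M_n=M_{K_n}$ for the coinvariants. By projectivity, the norm maps identify $M_n$ with the $K_n$-invariants of the smooth representation $\varinjlim M_n$. One recovers $M$, with its action of $G$, as the inverse limit of these invariants under the traces. The same holds modulo $p^r$.

Fix a non-principal ultrafilter $\cU$ on $\mathbb{N}$, and let $C^*$ be the completed ultrapower of $C$. There are compatible maps $\prod_\cU\cO_C/p^r\to\cO_{C^*}/p^r$. For a finitely generated $B$-module $N$ and a given $r\geq 1$, put
\[
N^\dagger=\varprojlim_J\,\big(N/(J,p^r)N\big)\otimes\cO_{C^*},
\]
where $J$ runs over the open ideals of $B$. The tensor product is over $\cO$, or over $\cO_n$ for modules built from $\Lambda_n$.

\begin{defn}\label{whittaker}
Let $T$ be a finitely generated $B_0$-module with an action of $\cH$. A \emph{Whittaker structure of type $T$} on an admissible module $M$ is the data, for each $r$, of an equivalence of direct systems
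\[
\big((\Lambda_n\hot_\cO T)^\dagger\big)_n\longrightarrow\big(M_n^\dagger\big)_n
\]
which is linear over $B$, $\cO_{C^*}$ and $\cH$, and is $G$-equivariant on direct limits.
\end{defn}

By lemma \ref{inverse}, such equivalences are preserved by base change in $B_0$ and by completed tensor products over $\cO$.

\begin{prop}\label{rigid}
Two admissible modules $M$ and $M'$ with Whittaker structures of the same type are isomorphic, after a finite extension of $E$.
\end{prop}
\begin{proof}
Fix $r$. The direct limits of $M_n^\dagger$ and $M_n'^\dagger$ receive equivariant almost isomorphisms from the same module. For any $\epsilon$, we therefore obtain equivariant maps $f$ and $f'$ between them, in opposite directions, whose composites are $p^\epsilon$. Taking $K_n$-invariants gives maps between $M_n^\dagger$ and $M_n'^\dagger$.

Choose a basis $(c_i)$ of the free $\cO/p^r$-module $\cO_{C^*}/p^r$, and write $f=\sum_ic_if_i$. Each $f_i$ defines a map $M/p^r\to M'/p^r$ which commutes with $B$, $G$ and $\cH$.

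Let $\overline M=M_1/\fm_BM_1$, define $\overline M'$ likewise, and let $m$ be the larger of their dimensions. Take $\epsilon$ so small that $p^{m\epsilon}\neq0$ in $\cO_{C^*}\otimes_\cO\bF$. Taking determinants shows that the two dimensions agree and that $\det(\sum c_i\bar f_i)\neq0$. Thus the polynomial $\det(\sum t_i\bar f_i)$, which has degree $m$ and involves finitely many variables, is non-zero.

If $\#\bF>m$, some $\cO$-linear combination of the $f_i$ is therefore bijective on $\overline M$. It is surjective by Nakayama's lemma. By symmetry there is a surjection in the other direction. Since each $M_n$ is noetherian, both are isomorphisms. The sets of isomorphisms $M/p^r\simeq M'/p^r$ are compact and non-empty, so their inverse limit is non-empty.
\end{proof}

\section{Integral Models at Deep Level}\label{models}
In this section we compare two notions of integrality for forms of parallel weight two. One is given by $q$-expansions and the other by a blow-up of the Pappas-Rapoport model. We work with $\SL_2$, and return to $\GL_2$ in section \ref{gl2}.

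\subsection{The models}
Write $F_p=F\otimes\bQ_p$, $\cO_p=\cO_F\otimes\bZ_p$ and $K_0=\SL_2(\cO_p)$. Here a \emph{tame level} is a compact open subgroup $K^p\subset\SL_2(\bA^p_{F,f})$ whose projection to some $\SL_2(F_v)$ is torsion-free. For a compact open subgroup $K\subset\SL_2(F_p)$, let
\[
Y_K=\SL_2(F)\backslash\mathfrak{H}^d\times\SL_2(\bA_{F,f})/K^pK,
\]
where $\mathfrak H$ is the upper half plane. We view it as a connected variety over $C$, and put $Y_n=Y_{K_n}$.

Let $\fX/\cO_C$ be a smooth projective toroidal compactification of the Pappas-Rapoport model $\fX^\circ$ of $Y_0$; see \cite[\S2]{RX}, \cite[\S7]{Dia} and \cite[\S2.1]{Mic}. Its special fiber is irreducible, and its ordinary locus is a dense open subset containing the boundary. The interior $\fX^\circ$ carries an abelian scheme $A$ with an action of $\cO_F$ and a prime-to-$p$ polarization. We write $\omega$ for its sheaf of invariant differentials. Changes of tame level are finite \'etale on $\fX^\circ$.

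Let $\fX_n$ be the normalization of $\fX$ in $Y_n$, and $Y_n^{\tor}$ its generic fiber. Since $C$ is algebraically closed, all such normalizations are finite and have reduced special fiber. In particular they are smooth at the generic points of the special fiber.

\begin{lem}\label{ordinary}
The ordinary locus of $\fX_n$ is smooth over $\cO_C$. On its interior, the pullback of $\Omega^1_{\fX_n}$ to $\fX_{n+1}$ has image $p\,\Omega^1_{\fX_{n+1}}$. The variety $Y_n^{\tor}$ is smooth, and $Y^{\tor}_{n+1}\to Y_n^{\tor}$ has ramification index $p$ along each boundary divisor.
\end{lem}
\begin{proof}
At an ordinary point of the interior, the completion of $\fX$ is a Serre-Tate formal torus. The extension class of $A[p^n]$ is given by the Serre-Tate coordinates. So the cover $\fX_n$ is a disjoint union of copies of this torus, each mapping by $[p^n]$.

Along the boundary, the Tate uniformization gives the same description with the formal torus replaced by a torus embedding. The character lattice is multiplied by $p^{-n}$ and the smooth fan is unchanged.
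\end{proof}

On the interior of $\fX_{d+1}$ we have the Hodge-Tate map $\HT:(\bZ/p^{d+1})^{2d}\to\omega/p^{d+1}$. Let $\mathcal I$ be the ideal generated by $p^{d+1}$ and the $d\times d$ minors of $\HT$. At each point, the minors generate an ideal containing $p^{d/(p-1)}$ by \cite[Th\'eor\`eme 3]{Far}. On the ordinary locus $\mathcal I$ is the unit ideal, so it extends over the boundary. For $n>d$ we let $\fW_n$ be the normalization in $Y_n$ of the blow-up of $\mathcal I$, following \cite{PS}. It agrees with $\fX_n$ over the ordinary locus.

\subsection{Fourier coefficients}
Let $\eta\in H^0(Y_K^{\tor},\Omega^d)$, that is, a cusp form of parallel weight two. For $g\in\SL_2(\bA_{F,f})$, write its pullback along $z\mapsto[z,g]$ as
\[
\sum_{\xi\gg0}a_\xi(\eta,g)\,q^\xi\dlog q.
\]
Here $\dlog q=\bigwedge_i\dlog q^{\xi_i}$ for a $\bZ$-basis $(\xi_i)$ of $\fd^{-1}$. For $u\in U(\bA_{F,f})$ and a rational diagonal matrix $b=\mathrm{diag}(y,y')$ with $y/y'\gg0$, we have
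\begin{equation}\label{transform}
a_\xi(\eta,ug)=\psi(\xi u)a_\xi(\eta,g),\qquad a_\xi(\eta,bg)=N_{F/\bQ}(y'/y)\,a_{\xi y/y'}(\eta,g).
\end{equation}
Give $U(\cO_p)$ volume one. Using the $p$-adic absolute value, put
\[
\mu(g,K)=\vol\big(U(F_p)\cap g_pKg_p^{-1}\big),\qquad\|\eta\|_K=\sup_{\xi,g}\left|\frac{a_\xi(\eta,g)}{\mu(g,K)}\right|.
\]

\begin{lem}\label{norm}
\begin{enumerate}
\item The norms are preserved by the action of $\SL_2(F_p)$, and the trace maps do not increase them.
\item We have $\|\eta\|_{K_n}\leq1$ if and only if $p^{nd}\eta$ extends to a section of the pullback of $\Omega^d_\fX(\log)$ to $\fX_n$. Furthermore, $\|\eta\|_{K_n}$ can be computed using only $g\in K_0$.
\end{enumerate}
\end{lem}
\begin{proof}
The invariance in (1) is clear. For $K'\subset K$ we have $a_\xi(\Tr\,\eta,g)=\sum_{k\in K/K'}a_\xi(\eta,gk)$. Group the terms into orbits under $U(F_p)\cap g_pKg_p^{-1}$. The orbit of $gk$ has $\mu(g,K)/\mu(gk,K')$ elements. By \eqref{transform}, it contributes either zero or this number times $a_\xi(\eta,gk)$. This proves (1).

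For (2), suppose that $p^{nd}a_\xi(\eta,g)$ is integral for all $g\in K_0$. The elementary symmetric functions in the $K_0/K_n$-conjugates of $p^{nd}\eta$ are then sections of powers of $\Omega^d(\log)$ on $Y_0^{\tor}$ with integral $q$-expansion at one cusp. They extend over $\fX$, because its special fiber is irreducible. By normality $p^{nd}\eta$ extends over $\fX_n$.

If it extends, then $p^{nd}a_\xi(\eta,g)$ is integral for all $g\in\SL_2(\cO_{F,(p)})$. By strong approximation, every $g$ is such an element up to $K^pK_n$ on the right and the rational Borel subgroup on the left. Formula \eqref{transform} now gives $\|\eta\|_{K_n}\leq1$.
\end{proof}

Let $\cP_n\subset H^d(Y_n^{\tor},\cO_Y)$ be the lattice which is Serre dual to the unit ball of $\|\cdot\|_{K_n}$. Pullback is dual to trace, so the $\cP_n$ form a direct system. The lattice defined by a model is described by the following form of Grothendieck duality.

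\begin{lem}\label{duality}
A form $\eta\in H^0(Y_n^{\tor},\Omega^d)$ takes integral values on $H^d(\fW_n,\cO_\fW)$ if and only if it is regular at every generic point of the special fiber of $\fW_n$.
\end{lem}
\begin{proof}
Choose a finite map $f:\fW_n\to\bP=\bP^d_{\cO_C}$. Then
\[
\Hom(H^d(\fW_n,\cO_\fW),\cO_C)=\Hom(f_*\cO_\fW,\Omega^d_\bP).
\]
A homomorphism $f_*\cO_\fW\to\Omega^d_\bP[1/p]$ is integral if and only if it is so at the generic point of the special fiber of $\bP$. Near that point $f$ is a finite flat map of smooth schemes, so the trace identifies $f_*\Omega^d_\fW$ with $\mathcal{H}om(f_*\cO_\fW,\Omega^d_\bP)$.
\end{proof}

\subsection{Moving towards the ordinary locus}
Consider a point $y$ of $Y_\infty=\varprojlim Y_n$ with values in a complete algebraically closed field $C'\supset C$, at which $A$ has good reduction. The level structure is an $\cO_p$-basis $e_1,e_2$ of $T_pA$. Put $\alpha_i=\HT(e_i)\in\omega_y$. The Hodge-Tate period of $y$ is $(\alpha_1:\alpha_2)\in(\bP^1)^d$, and the period map is $\SL_2(F_p)$-equivariant.

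Let $\mathbb B_k\subset(\bP^1)^d$ be the polydisc $\alpha_2\in p^k(\cO_F\otimes\cO_{C'})\alpha_1$. Fix a $\bZ$-basis $b_1,\dots,b_d$ of $\cO_F$, and let
\[
s(y)=b_1\alpha_1\wedge\dots\wedge b_d\alpha_1\in\det\omega_y.
\]
We measure $s(y)$ against a generator of the $\cO_{C'}$-module $\det\omega_y$.

\begin{lem}\label{near}
For each $\epsilon$ there is a $k$ such that $|s(y)|\geq|p|^\epsilon$ whenever the period of $y$ lies in $\mathbb B_k$. For each $k$, finitely many $\SL_2(F_p)$-translates of $\mathbb B_k$ cover $(\bP^1)^d$.
\end{lem}
\begin{proof}
The first statement is invariant under prime-to-$p$ isogeny, so we may fix the tame level. The good reduction locus of the adic space $Y_\infty$ is spectral. Its subsets on which $|s|\leq|p|^\epsilon$ and the period lies in $\mathbb B_k$ are quasi-compact, open, and decrease with $k$. If none is empty, they have a common point, which we may take to have rank one. There $\alpha_2=0$, so the Hodge-Tate filtration is $\bQ_p$-rational. By \cite[Theorem B]{SW}, $A$ is then ordinary. Hence the image of $\HT$ generates $\omega_y$ and $|s|=1$, a contradiction.

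For the second statement, consider the vectors $\alpha_1+j\alpha_2$ for $0\leq j\leq d$. At each embedding of $F$, at most one of them has size less than $|d!|\max(|\alpha_1|,|\alpha_2|)$. So one of them avoids this at every embedding. For this $j$ we have $\alpha_2\in p^{-c}(\cO_F\otimes\cO_{C'})(\alpha_1+j\alpha_2)$, with $c$ depending only on $F$. A unipotent matrix followed by a diagonal one moves this region into $\mathbb B_k$.
\end{proof}

The next lemma bounds the ramification of the tower from below. It is sharp on the ordinary locus, by lemma \ref{ordinary}.

\begin{lem}\label{schwarz}
Let $V$ be the local ring of a normal model of $Y_m$ at a generic point of its special fiber, and suppose that $A$ has good reduction over $V$. Let $y\in Y_\infty(C')$ lie above this point. Then a generator of $\Omega^d_\fX$ pulls back to an element of $\Omega^d_{V/\cO_C}$ of norm at most $|p|^{md}|s(y)|^{-2}$.
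\end{lem}
\begin{proof}
Let $\KS:\omega\otimes\omega\to\Omega^1$ be the Kodaira-Spencer map. On the generic fiber it defines an isomorphism
\[
\theta:(\det\omega)^{\otimes2}\to\Omega^d,\qquad(b_1\alpha\wedge\dots\wedge b_d\alpha)^{\otimes2}\mapsto\bigwedge_i\KS(\alpha,b_i\alpha).
\]
On a Serre-Tate torus, $\KS(\HT(e),\HT(e'))$ is the logarithmic differential of the corresponding Serre-Tate coordinate \cite[Main Theorem 3.7.1]{Katz}. So $\theta$ is an integral isomorphism on the ordinary locus. The complement of the ordinary locus and the generic fiber has codimension two. Hence $\theta$ is an isomorphism on $\fX^\circ$.

Now let $P\in A[p^m](V)$. Through the polarization, $P$ defines a $\mu_{p^m}$-torsor on $A$. The logarithmic differentials of its local equations glue modulo $p^m$ to a section of $\Omega^1_{A/\cO_C}$, whose image in $\Omega^1_{A/V}$ is $\HT(P)$. The Kodaira-Spencer map is the obstruction to the existence of such a lift. Therefore $\KS(\HT(P),\cdot)\equiv0\pmod{p^m}$.

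All $p^m$-torsion points are defined over $V$. It follows that $\theta(s(y)^{\otimes2})$ lies in $p^{md}\,\Omega^d_{V/\cO_C}\otimes\cO_{C'}$, which is the claim.
\end{proof}

\begin{prop}\label{compare}
The image of $H^d(\fW_n,\cO_\fW)$ in $H^d(Y_n^{\tor},\cO_Y)$ contains $\cP_n$. The quotients form a null system, uniformly in the tame level.
\end{prop}
\begin{proof}
We prove the dual statements, using lemma \ref{duality}. Suppose that $\eta$ is regular at the generic points of the special fiber of $\fW_n$. These include the generic points of the special fiber of $\fX_n$, which are all ordinary. By lemmas \ref{ordinary} and \ref{norm}(2), $\|\eta\|_{K_n}\leq1$. This gives the inclusion.

Now fix $n$ and $\epsilon$. Choose $k$ as in lemma \ref{near} for $\epsilon/2$, and finitely many $g_i$ such that the $g_i^{-1}\mathbb B_k$ cover $(\bP^1)^d$. Choose $n_1\geq n$ such that $K_{n_1}$ preserves each $g_i^{-1}\mathbb B_k$. Then choose $m$ and $n'$ with
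\[
K_{n'}\subset g_i^{-1}K_mg_i\subset K_{n_1}\qquad\text{for all }i.
\]
None of these choices involves the tame level. Let $\eta$ have level $K_{n'}$ and norm at most $|p|^\epsilon$. We must show that its trace to $Y_n$ is regular at the generic points of the special fiber of $\fW_n$. Traces along finite flat maps of smooth schemes preserve regularity, so we may replace $n$ by $n_1$.

Let $w$ be a generic point of the special fiber of $\fW_{n_1}$. It has good reduction, and for some $i$ all its lifts to $Y_\infty$ have period in $g_i^{-1}\mathbb B_k$. Let $K'=g_i^{-1}K_mg_i$, and let $\eta'$ be the trace of $\eta$ to $Y_{K'}$. It suffices to show that $\eta'$ is regular at each point $w'$ above $w$ in the normalization of $\fW_{n_1}$ in $Y_{K'}$.

Use $g_i$ to identify $Y_{K'}$ with $Y_m$. The point $w'$ still has good reduction, and now has a lift with period in $\mathbb B_k$. By lemma \ref{norm}, $p^{md-\epsilon}\eta'$ is an integral section of the pullback of $\Omega^d_\fX$ at $w'$. By lemmas \ref{near} and \ref{schwarz}, that pullback is divisible by $p^{md-\epsilon}$ at $w'$. Hence $\eta'$ is regular there.
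\end{proof}

\section{A $q$-Expansion Principle for Completed Cohomology}\label{qexp}
In this section we show that the coherent cohomology of the $\fW_n$ computes \'etale cohomology in the limit, uniformly in the tame level. We then deduce Theorem \ref{qintro}.

\subsection{Nearby cycles}
For a flat $\cO_C$-algebra $R$, topologically of finite type, put
\[
\cC(R)=\mathrm{Cone}\big(R/p\to R\Gamma_{\text{\'et}}(\mathrm{Spa}(R[1/p]),\cO^+/p)\big).
\]
We use three facts about this complex.
\begin{enumerate}
\item[(a)] Each $H^j\cC(R)$ is an almost finitely generated $R$-module.
\item[(b)] Its formation commutes with \'etale base change in $R$.
\item[(c)] If the completed direct limit of a sequence $(R_i)$ is the ring of integers of an affinoid perfectoid space, then $\varinjlim H^j\cC(R_i)$ is almost zero.
\end{enumerate}
Facts (a) and (b) are part of Zavyalov's theorem on $p$-adic nearby cycles \cite[\S1.4]{Zav}. Fact (c) is the almost acyclicity of $\cO^+/p$ on affinoid perfectoid spaces \cite[\S4]{Sch1}. Together, (a) and (c) show that the system $(H^j\cC(R_i))$ in (c) is null.

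\begin{prop}\label{acyclic}
For each $r$, the natural almost maps
\[
H^d(\fW_n,\cO_\fW)/p^r\longrightarrow H^d(Y_n,\bZ/p^r)\otimes\cO_C
\]
form an equivalence, uniformly in the tame level.
\end{prop}
\begin{proof}
The maps are the composites of
\[
H^d(\fW_n,\cO_\fW/p^r)\to H^d(Y_n^{\tor},\cO^+/p^r)\xleftarrow{\ \approx\ }H^d(Y_n^{\tor},\bZ/p^r)\otimes\cO_C\to H^d(Y_n,\bZ/p^r)\otimes\cO_C.
\]
The first term equals $H^d(\fW_n,\cO_\fW)/p^r$, since $H^{d+1}$ vanishes. The middle arrow is an almost isomorphism by \cite[Theorem 5.1]{Sch1}. Let $j$ be the inclusion of $Y_n$ in $Y_n^{\tor}$. By lemma \ref{ordinary}, $R^ij_*\bZ/p^r$ dies after $r$ steps for $i>0$. So the last arrow is a uniform equivalence.

For the first arrow we may take $r=1$, by d\'evissage. By the hypercohomology spectral sequence, it is enough to show that the cohomology sheaves of $\cC$ on the $\fW_n$ are uniformly null. This is a local question on the $p$-adic completions. We treat the interior and the ordinary locus separately.

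\emph{The interior.} First fix one small principal tame level, with a principal polarization. We use \cite[Theorem 4.1.1]{Sch2}. It covers the minimal compactification at infinite level by the loci $V_J$ on which a given minor of $\HT$ has maximal absolute value. Each $V_J$ is affinoid perfectoid, and its ring of integers is the completed limit of those at finite level. This property passes to rational subsets.

The scheme $\fX^\circ$ is a projective modification of the Deligne-Pappas model, which is finite over the Siegel moduli space. So $\fX^\circ$ is covered by affine opens whose generic fibers are rational subsets of loci $\{|f|=1\}$, for integral Siegel cusp forms $f$. Each such generic fiber meets $V_J$ in a rational subset of $V_J$. These intersections are exactly the generic fibers of the standard affine charts of the blow-up $\fW_n$. By (a) and (c), the system is null on the interior at this tame level.

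Any other tame level shares with this one a common finite \'etale cover of the interior, and the towers $\fW_n$ agree after pullback to it. By (b), the same $n'$ works for every tame level.

\emph{The ordinary locus.} Here changes of tame level ramify along the boundary, so we compare with a universal tower instead. Let $P_0=\cO_C\langle u_1,\dots,u_d\rangle$. Given $P_i$, let $P_{i+1}$ be the ring of restricted power series with two variables $u',u''$ for each variable $u$ of $P_i$. Map $P_i$ to $P_{i+1}$ by
\[
u\longmapsto(u')^p+pu''.
\]
Modulo $p$, the direct limit is the base change to $\cO_C/p$ of a perfect ring. Its completion is therefore perfectoid, and $(H^j\cC(P_i))$ is null.

By lemma \ref{ordinary}, the ordinary locus of $\fW_n$ is covered by affine opens $\mathrm{Spf}\,R_0$ with $R_0$ \'etale over $P_0$. Let $\mathrm{Spf}\,R_i$ be the preimage of $\mathrm{Spf}\,R_0$ in $\fW_{n+i}$. The same lemma gives $df\in p\,\Omega^1_{R_{i+1}}$ for $f\in R_i$, as this can be checked on a dense open subset. By the Cartier isomorphism, $f$ is a $p$-th power in $R_{i+1}/p$.

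We can thus extend $P_0\to R_0$, step by step, to compatible maps $P_i\to R_i$. By (b), the image of $H^j\cC(P_0)$ generates $H^j\cC(R_0)$. Hence $H^j\cC(R_0)\to H^j\cC(R_i)$ is killed by $p^\epsilon$ for an $i$ which depends only on $d$ and $\epsilon$.
\end{proof}

These maps respect the prime-to-$p$ Hecke correspondences. Indeed, $H^d(\fW_n,\cO_\fW)$ is unchanged by refining the cone decomposition, since toric modifications have no higher direct images. It therefore has pullback and trace maps for changes of tame level. The traces on $\cO^+/p^r$ and on $\bZ/p^r$ are compatible, since both are sums over fibers weighted by ramification degrees. Finally, an element of $\GL_2(\cO_{F,(p)})$ with totally positive determinant acts through a prime-to-$p$ isogeny. It preserves $\mathcal I$, and so gives isomorphisms between the models at conjugate tame levels.

\subsection{The group $\GL_2$}\label{gl2}
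Let $\zeta$ be a totally even Hecke character of finite order prime to $p$, and let $Z'\subset\bA_{F,f}^\times$ be its kernel. We consider tame levels $K^p=\prod K_v\subset\GL_2(\bA_{F,f}^p)$ such that:
\begin{itemize}
\item $\zeta$ is trivial on $K^p\cap Z$, and $K^p$ contains the scalars $\det K^p$;
\item $K_v=K_{v,a}$ with $a\geq2$ for at least one $v$.
\end{itemize}
Put
\[
X_n=\GL_2(F)\backslash(\bC-\bR)^d\times\GL_2(\bA_{F,f})/K^pK_nZ'.
\]
The second condition makes the arithmetic groups torsion-free modulo the center. The components of $X_n$ are represented by elements $t(y)$ with $y\in(\bA^p_{F,f})^\times$, independently of $n\geq1$.

If $\gamma$ lies in the arithmetic group of a component, then $\gamma^2/\det\gamma$ lies in the corresponding congruence subgroup of $\SL_2(F)$. So each component is the quotient of some $Y_n$ by a finite $2$-group. The cohomology of $X_n$ is thus a direct summand of that of a disjoint union of varieties $Y_n$. The projector, and the prime-to-$p$ Hecke operators of $X_n$, are built from the correspondences just described.

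We define $a_\xi(\eta,g)$, the norms and the lattices $\cP_n$ for $X_n$ by the same formulas as before, now with $g\in\GL_2(\bA_{F,f})$. By \eqref{transform} and lemma \ref{norm}, the norm is the maximum of the norms on the $Y_n$, and
\begin{equation}\label{mirabolic}
\|\eta\|_{K_n}=\sup\big\{\,|a_1(\eta,t(y)g)/\mu(g,K_n)|\ :\ y\in(\bA_{F,f}^p)^\times,\ g\in G\,\big\}.
\end{equation}
Passing to the limit over $r$ in the maps of proposition \ref{acyclic} gives the Hodge-Tate map
\[
\iota:H^d(X_n^{\tor},\cO_X)\to H^d(X_n,\cO)\otimes_\cO C.
\]
It is independent of the compactification and functorial. Hence it commutes with Hecke operators and, in the limit, with $G$.

\begin{thm}\label{qthm}
Let $\be$ be an idempotent which is a $p$-adic limit of prime-to-$p$ Hecke operators, such that $\be H^d(X_n,\cO)$ is torsion-free for all $n$. Then $\iota$ maps $\be\cP_n$ into $\be H^d(X_n,\cO)\otimes\cO_C$. Modulo $p^r$ it is an equivalence, uniformly in $K^p$ and $\be$.
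\end{thm}
\begin{proof}
By proposition \ref{compare}, every element of $\cP_n$ lifts to $H^d(\fW_n,\cO_\fW)$. Its image under $\be\iota$ is therefore almost integral. It is integral because the target lattice is finite free.

Let $c\in\be H^d(X_n,\cO)$. By proposition \ref{acyclic}, at a uniformly bounded level $p^\epsilon c$ is congruent modulo $p^r$ to the image of a class in $H^d(\fW,\cO_\fW)$. By proposition \ref{compare}, at a further bounded level $p^\epsilon$ times this class lies in $\cP$. Applying $\be$ shows that the cokernel is uniformly null.

Let $h\in\be\cP_n$ satisfy $\iota(h)\equiv0\pmod{p^r}$, and lift it to $\tilde h\in H^d(\fW_n,\cO_\fW)$. Choose a Hecke operator $\tau$ which agrees with $\be$ modulo $p^r$ on both $\cP_n$ and $H^d(X_n,\cO)$. Compose it with the projector from the $Y_n$ to $X_n$. Then $\tau\tilde h$ has almost zero image in \'etale cohomology modulo $p^r$. By the same two propositions, $p^{2\epsilon}\tau h\in p^r\cP_{n'}$ for a uniform $n'$. Since $\tau h\equiv h\pmod{p^r}$, the kernel is uniformly null.
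\end{proof}

Theorem \ref{qintro} is the case where $\be$ is the localization at $\fm$. We verify the torsion-freeness in section \ref{patching}.

\section{Local-Global Compatibility}\label{global}
In this section we construct a Whittaker structure on the patched module, and prove the main theorem.

\subsection{Patching}\label{patching}
Fix a global datum $(F,\bar r,S)$. Let $K_S=\prod_{v\in S}K_{v,a}$, with $a\geq2$ large enough that $R_{v,a}=R_v$ and \eqref{derivative} holds. Let $\cH$ be the Hecke algebra of $K_S$ over $\cO$, and put
\[
\Lambda_S=\widehat{\textstyle\bigotimes}_{v\in S}\Lambda_{v,a},\qquad e_S=\textstyle\prod_{v\in S}e_v\in\cH.
\]
Let $\fm$ be the maximal ideal of the spherical Hecke algebra attached to $\bar r$. The center acts by $\zeta$ on any localization at $\fm$.

Caraiani and Tamiozzo show in \cite[Theorem A]{CT} that, at neat level, the mod $p$ cohomology localized at $\fm$ agrees with its compactly supported version and lies in degree $d$. The same holds for $X_n$. Indeed, the boundary cohomology is Eisenstein, Hochschild-Serre gives vanishing below degree $d$, and Poincar\'e duality gives vanishing above it. Hence $H^d(X_n,\cO)_\fm$ is free over $\cO[K_1/K_n]$. We identify homology and cohomology by Poincar\'e duality, so that
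\[
\widetilde H_d(K^p)_\fm=\varprojlim_{\rm trace}H^d(X_n,\cO)_\fm.
\]
Completed cohomology is its continuous dual, with the transposed Hecke action.

We now apply the Taylor-Wiles-Kisin method \cite{Ki2} at infinite level \cite{CEG1}, in the form with ultrafilters \cite[\S3]{GN}. Choose a sequence of Taylor-Wiles sets $Q$, indexed by $\mathbb N$. We say that a statement holds for \emph{most} $Q$ if it holds on a set in $\cU$.

For $v\in Q$, let $K_v$ be the subgroup of the Iwahori group on which the ratio of the diagonal entries is trivial in the maximal $p$-quotient of $k_v^\times$. Let $\be_Q$ be the localization at $\fm$ and at a chosen residual eigenvalue of $[K_vt(\varpi_v^{-1})K_v]$ for each $v\in Q$. Put $M_{Q,n}=\be_QH^d(X_n,\cO)$, formed at this tame level. Let $\bT_{Q,n}$ be the image of the global deformation ring in its endomorphisms. It is reduced and finite flat over $\cO$. It contains the spherical operators, and the operators $[K_vt(y^{-1})K_v]$ for $v\in Q$ and $0\neq y\in\cO_v$.

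Write $w$ for the framing variables, and put
\[
B_0=R_S\llbracket x_1,\dots,x_g\rrbracket,\qquad B=R_p\hot B_0,\qquad B_n=R_{p,n}\hot B_0.
\]
The method gives surjections $B\to\bT_{Q,n}\llbracket w\rrbracket$. They factor through $B_n$ by classical local-global compatibility. It also gives an admissible $B$-module $M_\infty$ with
\[
(M_\infty)_n=\varprojlim_J\prod_\cU M_{Q,n}\llbracket w\rrbracket/J,\qquad M_\infty\otimes_BR_{F,S}=\widetilde H_d(K^p)_\fm.
\]
Each $(M_\infty)_n$ is a maximal Cohen-Macaulay module over the reduced ring $B_n$.

We need to know that $(M_\infty)_n$ is \emph{faithful} over $B_n$. This follows from the theorem on modular lifts with prescribed local behavior, due to Khare-Wintenberger, Kisin, Gee and Barnet-Lamb-Gee-Geraghty. Under our hypotheses, it says that any choice of irreducible components of the $R_{v,n}$ for $v|p$ and of the $R_v$ for $v\in S$ is realized by a modular lift of $\bar r$ unramified elsewhere. See \cite[\S3.1]{Gee} and \cite{BLGG}. For the finiteness and modularity statements needed when there is monodromy above $p$, see \cite[Theorem 6.1.1]{Sno} and \cite[Th\'eor\`eme 3.2.2]{BD}.

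Such a lift is generic at every place, so it gives a smooth point of $B_n[1/p]$ in the support of $(M_\infty)_n$. That support is a union of components, so it is everything.

\subsection{Poincar\'e series}
Let $\Sigma=S\cup\{v|p\}$, $G_\Sigma=\prod_{v\in\Sigma}G_v$, $K_\Sigma=K_nK_S$ and $\cW=\bigotimes_{v\in\Sigma}\cW_v$. Let $y_0$ be an idele which is $1$ on $\Sigma$ and generates $\fd^{-1}$ elsewhere. For $\varphi\in\cW^{K_\Sigma}$, consider the functional
\[
\eta\longmapsto\sum_{g\in ZU\backslash G_\Sigma/K_\Sigma}\frac{\varphi(g)\,a_1(\eta,t(y_0)g)}{\vol(U\cap gK_\Sigma g^{-1})}=\frac{1}{\vol(K_\Sigma Z/Z)}\int_{ZU\backslash G_\Sigma}\varphi(g)\,a_1(\eta,t(y_0)g)\,dg
\]
on cusp forms with central character $\zeta^{-1}$. It lies in $\cP_n$, and we denote its $\be_Q$-component by $P(\varphi)$. The second expression shows that $P$ is compatible with the transition maps, and commutes with $G$ and $\cH$.

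Put $N_n=\Lambda_n\hot\Lambda_S\llbracket x_1,\dots,x_g\rrbracket$. It is a finitely generated module over $B_n\otimes\cO_n$. Let $\cP^\circ_{Q,n}$ be the maximal $p$-torsion-free quotient of $N_n\otimes_B\bT_{Q,n}$.

\begin{lem}\label{poincare}
The map $P$ induces an isomorphism $\cP^\circ_{Q,n}\otimes_{\cO_n}\cO_C\simeq\be_Q\cP_n$.
\end{lem}
\begin{proof}
By multiplicity one,
\[
\be_QH^d(X_n^{\tor},\cO_X)=\bigoplus_{x:\bT_{Q,n}\to C}\ \bigotimes_{v\in\Sigma}\pi(x_v)^{K_{\Sigma,v}}.
\]
The $x$-component of $P$ is an equivariant map out of $\cW$. It is non-zero, because at each $v\notin\Sigma$ the Whittaker function of the relevant eigenvector is non-zero at $t(y_{0,v})$. Hence it is a non-zero multiple of the map used to define the local lattices. By the description of the fibers in proposition \ref{lattice}, $P$ identifies $\cP^\circ_{Q,n}\otimes\cO_C$ with the finitely generated lattice
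\[
\bT_{Q,n}\cdot P(\cW^{K_\Sigma})\subset\be_Q\cP_n.
\]

To prove equality, it suffices to show that this lattice contains the $\be_Q$-component of each functional in \eqref{mirabolic}. Let $v\notin\Sigma$. Multiplying the argument of $a_1$ by $t(y)$, with $y\in F_v^\times$, gives zero if $y\notin\cO_v$. For $y\in\cO_v$ it has the same effect, up to a power of the norm of $v$, as applying a Hecke operator at $v$ to the functional. That operator is spherical if $v\notin Q$, and is $[K_vt(y^{-1})K_v]$ if $v\in Q$. In both cases it lies in $\bT_{Q,n}$. The components at $\Sigma$ are accounted for by the functions $\varphi_g$.
\end{proof}

\begin{lem}\label{limit}
For each $n$ and each open ideal $J\subset B$, the natural map $N_n/J\to\cP^\circ_{Q,n}\llbracket w\rrbracket/J$ is an isomorphism for most $Q$.
\end{lem}
\begin{proof}
Let $I_Q$ be the kernel of $B_n\to\bT_{Q,n}\llbracket w\rrbracket$. We first note that $\cP^\circ_{Q,n}\llbracket w\rrbracket$ is the maximal $p$-torsion-free quotient of $N_n/I_Q$. Indeed, both are generated by the $\varphi_g$, and both become vector bundles on inverting $p$. Their fibers are the same quotients of $\cW^{K_\Sigma}[1/p]$, since $\pi(x)$ does not depend on the frame.

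By proposition \ref{lattice}, $N_n$ embeds in a finite free $B_n$-module $B_n^s$. As $B_n/I_Q$ has no $p$-torsion, the kernel of $N_n\to\cP^\circ_{Q,n}\llbracket w\rrbracket$ lies in $I_QB_n^s$. By the Artin-Rees lemma, it now suffices to show, for each $k$, that $I_Q\subset\fm_{B_n}^k$ for most $Q$.

If not, choose $f_Q\in I_Q\setminus\fm_{B_n}^k$ for most $Q$. Let $f$ be their limit along $\cU$ in the compact ring $B_n$. Then $f\notin\fm_{B_n}^k$. But $f_Q$ kills $M_{Q,n}\llbracket w\rrbracket$, so $f$ kills $(M_\infty)_n$. This contradicts faithfulness.
\end{proof}

\begin{prop}\label{patched}
The module $M_\infty$ has a Whittaker structure of type $\Lambda_S\llbracket x_1,\dots,x_g\rrbracket$.
\end{prop}
\begin{proof}
Fix $r$. By Theorem \ref{qthm} and lemma \ref{poincare}, the maps
\[
\iota\circ P:\cP^\circ_{Q,n}\otimes\cO_C/p^r\longrightarrow M_{Q,n}\otimes\cO_C/p^r
\]
form an equivalence, uniformly in $Q$. Given $n$ and $\epsilon$, lemma \ref{inverse} supplies Hecke-linear maps $\Psi_Q$ in the other direction, from level $n$ to a level $n'$ \emph{independent of $Q$}.

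Adjoin the variables $w$ and reduce modulo an open ideal $J\subset B$. By lemma \ref{limit}, we obtain for most $Q$ maps between the finite modules $N_\bullet/(J,p^r)$ and $(M_\infty)_\bullet/(J,p^r)$, with coefficients in $\cO_C/p^r$. Take the ultraproduct over $Q$, extend scalars to $\cO_{C^*}/p^r$, and pass to the limit over $J$.

This gives equivariant maps $N_n^\dagger\to(M_\infty)_n^\dagger$, and maps $\Psi:(M_\infty)^\dagger_n\to N_{n'}^\dagger$. Their composites are $p^\epsilon$ times the transition maps. We conclude by lemma \ref{inverse}.
\end{proof}

\subsection{The main theorem}
\begin{proof}[Proof of Theorem \ref{main}]
Fix one global datum with local datum $\cD$, and mark its objects with a prime. By \eqref{derivative} and proposition \ref{patched}, $e_{S'}M'_\infty$ has a Whittaker structure of type $B_0'$. After enlarging $E$, choose a homomorphism $B'_0\to\cO$, and define
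\[
L_\cD=e_{S'}M'_\infty\otimes_{B_0'}\cO.
\]

Now take any global datum with local datum $\cD$, and put $T=\Lambda_S\llbracket x_1,\dots,x_g\rrbracket$. Consider the modules
\[
M_\infty\hot_\cO B_0'\qquad\text{and}\qquad e_{S'}M_\infty'\hot_\cO T
\]
over $R_p\hot B_0\hot B_0'$. They are admissible, because $B_0'$ and $T$ are flat over $\cO$. Both have Whittaker structures of type $T\hot B_0'$. They are therefore isomorphic, by proposition \ref{rigid}. Specializing along $B'_0\to\cO$ gives
\[
M_\infty\simeq L_\cD\hot_\cO T.
\]
Tensoring over $B$ with $R_{F,S}$ gives the formula for completed homology.

It remains to see that $L_\cD$ does not depend on the choices made. We have $e_SM_\infty\simeq L_\cD\hot B_0$, so $L_\cD$ is an $\cO\llbracket K_1\rrbracket$-summand of $M_\infty$. It is thus an admissible $R_p$-module. By specialization it has a Whittaker structure of type $\cO$. This notion involves only $\cD$, and it determines $L_\cD$ by proposition \ref{rigid}.
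\end{proof}

We finish by separating the places above $p$. For $v|p$, let $K_1^v$ be the product of the groups $K_{v',1}$ over the other places $v'$ above $p$.

\begin{cor}\label{oneplace}
Let $\cD$ and $\cD'$ be the local data of two global data, and suppose that they share a component $(F_v,\bar\rho_v)$. Let $m$ and $m'$ be the dimensions of $\pi_\cD^{K_1}$ and $\pi_{\cD'}^{K_1}$, which are finite and non-zero. Then there is an isomorphism of representations of $\GL_2(F_v)$
\[
\big(\pi_\cD^{K_1^v}\big)^{\oplus m'}\simeq\big(\pi_{\cD'}^{K_1^v}\big)^{\oplus m}.
\]
\end{cor}
\begin{proof}
The module $L_\cD\hot L_{\cD'}$ has a Whittaker structure of type $\cO$ for the collection $\cD\sqcup\cD'$. The lattices of this collection are symmetric in the two copies of $v$. By proposition \ref{rigid}, the module is isomorphic to the one obtained by exchanging the two copies of $R_v[G_v]$. Now reduce modulo the maximal ideal, take coinvariants under the first congruence subgroups of all factors except one copy of $G_v$, and dualize.
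\end{proof}

\end{document}
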